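\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cost}{cost}

\title{Well-spacedness in every genus and the realizability of balanced functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the realizability problem for balanced functions on trivalent tropical curves of arbitrary genus. A function is realizable if and only if each of finitely many explicit minima, taken over flows from break divisors, is attained at least twice. In genus one this is Speyer's well-spacedness condition. The condition remains sufficient for curves of arbitrary valence. In genus two we give a necessary and sufficient criterion in closed form, with no restriction on valence. It completes the sufficient criteria of Lam--Ng--Ranganathan: their non-effective length hypothesis can be deleted from one theorem and replaced by a sharp bound in the other. We also show that, when neither genus nor valence is restricted, the problem contains the Hurwitz existence problem for rational functions.
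\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper extends the well-spacedness condition from genus one to all genera, and proves that it characterizes the realizable functions on trivalent tropical curves.

\subsection{The problem}
A \emph{tropical curve} $\Gamma$ is a finite connected metric graph with rational edge lengths $\ell(e)$, together with finitely many rays. All vertex genera are $0$. A function $F\colon\Gamma\to\RR$ is \emph{balanced} if it is continuous, linear with integer slope on each edge and ray, and its outgoing slopes sum to zero at each vertex. It is \emph{realizable} if it is the tropicalization of a rational function on a smooth pointed curve over a discretely valued field with residue field $\CC$. These are the conventions of \cite{LNR}. We always assume that $F$ is non-constant, and we want to read off its realizability from the graph and the edge lengths.

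\subsection{State of the art}
If $F$ contracts no cycle then it is realizable \cite{CFPU,LNR}. If $\Gamma$ is trivalent of genus one and its cycle is contracted, Speyer's theorem says that $F$ is realizable exactly when the distance from the cycle to the non-contracted part of $\Gamma$ is attained at least twice \cite{Sp}. Higher valence in genus one is treated in \cite{Ni,RSW}. In higher genus, Katz found necessary conditions \cite{Katz}, and Jensen and Ranganathan obtained sufficient conditions for chains of cycles \cite{JR}.

Lam, Ng, and Ranganathan \cite{LNR} found sufficient conditions in genus two that do not come from genus one. Their Theorems A and B concern a contracted $\Theta$ graph. They ask that the shortest paths to the non-contracted part leave from all three arcs of $\Theta$, or from a pair of conjugate points. Both theorems require the remaining paths to be sufficiently long, with no effective bound, and neither has a converse.

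There are also criteria valid in every genus that ask for the existence of auxiliary data, including algebraic maps at the vertices. Amini, Baker, Brugall\'e, and Rabinoff use tropical admissible covers \cite{ABBR1,ABBR2}. Luo and Manjunath characterize smoothable limit linear series of rank one \cite{LM}, and Benirschke describes the closure of the double ramification locus \cite{Ben}. Our aim is to eliminate the auxiliary data and reach a condition on lengths of Speyer's kind.

\subsection{Main results}
Consider the graph formed by all vertices of $\Gamma$ and the bounded edges on which $F$ is constant. Its connected components are the \emph{contracted components} of $F$. A vertex is \emph{critical} if it meets an edge or ray on which $F$ is not constant. Every contracted component contains a critical vertex.

\subsubsection{Arbitrary genus}
Let $G$ be a contracted component, of genus $h$. For a set $S$ of vertices, let $g(S)$ be the first Betti number of the induced subgraph $G[S]$. All divisors on $G$ are supported on vertices. A \emph{break divisor} is a divisor $B$ of degree $h$ with $B(S)\ge g(S)$ for every $S$. These are the integral break divisors of \cite{MZ,ABKS}, obtained by choosing a spanning tree and one endpoint of each edge outside it; we use only the inequalities.

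A \emph{flow} is an integral $1$-chain $\tau$ on $G$. Its boundary $\partial\tau$ records inflow minus outflow at each vertex, and its \emph{cost} is
\[
\cost(\tau)=\sum_e \binom{|\tau(e)|+1}{2}\,\ell(e).
\]

\begin{definition*}
Let $X$ be an effective divisor of degree $h-1$ on $G$. A \emph{critical flow} for $X$ is a pair $(\tau,c)$ of a flow and a critical vertex such that $X+c-\partial\tau$ is a break divisor. The component $G$ is \emph{well-spaced} if, for every $X$, at least two critical flows have minimal cost. The function $F$ is \emph{well-spaced} if all its contracted components are.
\end{definition*}

Thus a critical flow moves a break divisor to $X+c$. For $h=0$ the condition is empty. For $h=1$ we have $X=0$, the break divisors are the vertices of the cycle, and we recover Speyer's condition.

\begin{mainthm}\label{thm:A}
Let $F\colon\Gamma\to\RR$ be a balanced function on a tropical curve of any genus. If $F$ is well-spaced, then it is realizable. If every vertex of $\Gamma$ has valence at most three, then $F$ is realizable if and only if it is well-spaced.
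\end{mainthm}

In particular, in the trivalent case realizability does not depend on the values of the nonzero slopes.

\subsubsection{Genus two}
Suppose $\Gamma$ has genus two and $F$ contracts a subgraph $\Theta$ consisting of three arcs between two branch vertices. Let $G$ be the contracted component containing it. A vertex $x$ of $G$ is joined to $\Theta$ by a unique path $\gamma_x$. Write $\lambda(x)$ for its length, and call its endpoint $\bar x\in\Theta$ the \emph{location} of $x$. For $p\in\Theta$, let $a(p)$ be the distance to the nearer branch vertex. Put
\[
\kappa(p,q)=\begin{cases}\min\{a(p),a(q)\}&\text{if $p,q$ are interior to the same arc,}\\0&\text{otherwise,}\end{cases}
\]
and
\[
\langle x,y\rangle=\kappa(\bar x,\bar y)+\operatorname{length}(\gamma_x\cap\gamma_y).
\]
Two points of $\Theta$ are \emph{conjugate} if one is the image of the other under the involution that flips each arc. So the branch vertices are conjugate, and each midpoint is conjugate to itself. A critical vertex is \emph{simple} if exactly two of its flags are non-contracted.

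\begin{mainthm}\label{thm:B}
In this situation, assume that the critical vertices of $G$ are simple and do not lie on $\Theta$. Then $F$ is realizable if and only if, for every vertex $x$ of $G$, the minimum of
\[
\lambda(c)+\langle x,c\rangle
\]
over the critical vertices $c$ of $G$ is attained either at least twice, or at a vertex whose location is conjugate to that of $x$.
\end{mainthm}

The assumption is automatic for trivalent curves and is made only to shorten the statement. Theorem~\ref{thm:genus2} removes it and also treats the dumbbell and the figure eight. Together with Remark~\ref{rem:genus1}, it decides the realizability of every balanced function in genus two. The two theorems of \cite{LNR} take the following form.

\begin{maincor}\label{cor:C}
Suppose $\Gamma$ has genus two, with arbitrary valences, and $F$ contracts a subgraph $\Theta$. Let $\lambda_0$ be the minimum of $\lambda$ on the critical vertices of $G$.
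\begin{enumerate}[(i)]
\item If the interior of each arc contains the location of a critical vertex with $\lambda=\lambda_0$, then $F$ is realizable.
\item Suppose that distinct critical vertices $c_1,c_2$ with $\lambda=\lambda_0$ have conjugate locations. If every other critical vertex has $\lambda\ge\lambda_0+\langle c_1,c_2\rangle$, then $F$ is realizable. This bound cannot be lowered in general.
\end{enumerate}
\end{maincor}

\subsubsection{Arbitrary genus and valence}
A real function on the vertices of $G$ determines, at each vertex, an interpolation problem for one rational function on $\PP^1$. A \emph{potential} is a function that vanishes at the critical vertices and makes all these problems solvable. A \emph{barrier} makes them unsolvable at every non-critical vertex and at a highest critical vertex. See Definitions~\ref{def:solvable}, \ref{def:potential}, and~\ref{def:barrier}.

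\begin{mainthm}\label{thm:D}
Every contracted component carries either a potential or a barrier, and not both. A balanced function is realizable if and only if each of its contracted components carries a potential.
\end{mainthm}

In this generality the local problems cannot be avoided. Proposition~\ref{prop:hurwitz} encodes every instance of the Hurwitz existence problem for rational functions as the realizability problem for a balanced function.

\subsection{Outlook and techniques}
We start, as \cite{LNR} does, from the lifting theorem of \cite{ABBR1,ABBR2}, but we keep only the height function of a tropical cover. This first step is close to earlier work. Such a function appears in \cite{Katz} as the valuation of a logarithmic differential. Recovering the target tree from its superlevel sets is the bifurcation tree construction of \cite{LM}. Our local problems resemble those of \cite{Ben}, and the resulting criterion is analogous to the one for canonical divisors in \cite{MUW}. The simplicity of local Hurwitz problems at trivalent vertices is also used in \cite{CD}.

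The main step is to pass to a dual object. If no potential exists, we perturb a minimal candidate into a barrier. The argument is modelled on Dhar's burning algorithm \cite{Dhar} and on the dichotomy underlying the Riemann--Roch theorem for graphs \cite{BN}. A barrier then turns out to be a dual certificate, in the sense of linear programming, that a critical flow of minimal cost is unique.

We consider only the target $\RR$ and residue characteristic zero. For a map from a trivalent curve to $\RR^r$, Theorem~\ref{thm:A} gives a necessary condition for each integral projection to $\RR$. We do not claim that these conditions are sufficient.

\section{Tropical covers and potentials}

\subsection{Hurwitz modifiability}
A \emph{modification} of a tropical curve is obtained by attaching finitely many trees, all of whose ends are rays. It retracts onto the original curve. An \emph{$H$-modification} of $F$ is a piecewise linear map $\hat F\colon\hat\Gamma\to T$ from a modification of $\Gamma$ to a modification of $\RR$, compatible with $F$ under the retractions, with the following properties.
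\begin{enumerate}[(i)]
\item The slope of $\hat F$ on every edge and ray is a positive integer.
\item For $y\in\hat\Gamma$ and a tangent direction $\xi$ at $\hat F(y)$, the slopes of the directions at $y$ over $\xi$ have a sum $d_y$ that is independent of $\xi$.
\item For each $y$ there is a map $R_y\colon\PP^1\to\PP^1$ of degree $d_y$, with distinct points $p_e$ indexed by the directions at $y$ and distinct points $q_\xi$ indexed by the directions at $\hat F(y)$, such that $p_e$ maps to $q_{\hat F(e)}$ with ramification index equal to the slope along $e$.
\end{enumerate}

\begin{theorem}[{\cite{ABBR1,ABBR2}; in this form \cite[Section~1.5]{LNR}}]\label{thm:ABBR}
A balanced function is realizable if and only if it has an $H$-modification.
\end{theorem}

\subsection{Local problems}
Fix a contracted component $G$ of genus $h$, with vertex set $V$ and set of critical vertices $C$. A \emph{direction} at $v\in V$ is a half-edge of $G$ at $v$, so a loop gives two directions. Let $\phi\colon V\to\RR$. For a direction $e$ leading from $v$ to $w$, put
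\[
\delta_\phi(e)=\frac{\phi(w)-\phi(v)}{\ell(e)},\qquad
s_\phi(e)=\text{the least \emph{nonzero} integer that is at least }\delta_\phi(e).
\]
Call $e$ \emph{ascending} if $s_\phi(e)>0$ and \emph{descending} otherwise. Thus $e$ is descending exactly when $\delta_\phi(e)\le-1$.

Let $S_\phi(v)=\{w\in V:\phi(w)>\phi(v)\}$. We partition the ascending directions at $v$ into \emph{blocks}. Two distinct directions lie in the same block if they are the two halves of a loop, or if they lead to the same connected component of $G[S_\phi(v)]$.

\begin{definition}\label{def:solvable}
The function $\phi$ is \emph{solvable at $v$} if there are a non-constant rational function $R$ on $\PP^1$ and distinct points $p_e$, indexed by the directions and the non-contracted flags at $v$, such that:
\begin{enumerate}[(a)]
\item for ascending $e$, the function $R$ is finite at $p_e$, with ramification index at least $s_\phi(e)$;
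\item $R$ takes a single value on the points of each block;
\item if $v\notin C$, then $R$ has poles only at the points $p_e$ with $e$ descending, of order at most $|s_\phi(e)|$;
\item if $v\in C$, then $\operatorname{div}R=\sum a_ep_e$, where $e$ runs over the non-contracted flags and $a_e$ is the outgoing slope of $F$.
\end{enumerate}
\end{definition}

This problem depends on $\phi$ only through the integers $s_\phi(e)$ at $v$ and the set $S_\phi(v)$.

\begin{lemma}[Monotonicity]\label{lem:mono}
Suppose $\phi$ is solvable at $v$. If $s_\psi\le s_\phi$ on the directions at $v$ and $S_\psi(v)\subset S_\phi(v)$, then $\psi$ is solvable at $v$. In particular this holds if $\psi-\phi$ attains its maximum at $v$. The set of functions solvable at $v$ is closed in $\RR^V$.
\end{lemma}

\begin{proof}
Every block of $\psi$ is contained in a block of $\phi$, so a solution for $\phi$ is also a solution for $\psi$. If $\psi-\phi$ is maximal at $v$, then $\psi(w)-\psi(v)\le\phi(w)-\phi(v)$ for all $w$, which gives both hypotheses. For fixed $\psi$, both hypotheses also hold for all $\phi$ sufficiently near $\psi$. This proves closedness.
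\end{proof}

Adding $v$ to $G[S]$ raises the first Betti number by the number of loops at $v$, plus the number of edges from $v$ to $S$, minus the number of components of $G[S]$ that those edges reach. This increment is nondecreasing in $S$, so $g$ is supermodular. It also follows that
\[
\beta_\phi(v):=g\bigl(S_\phi(v)\cup\{v\}\bigr)-g\bigl(S_\phi(v)\bigr)=\sum_{\text{blocks }U}(|U|-1).
\]
We count the allowed poles and the imposed conditions at $v$ by
\begin{align*}
D_\phi(v)&=\sum_{e\text{ descending}}|s_\phi(e)|,\\
N_\phi(v)&=\sum_{\text{blocks }U}\Bigl(\sum_{e\in U}s_\phi(e)-1\Bigr)=\beta_\phi(v)+\sum_{e\text{ ascending}}(s_\phi(e)-1).
\end{align*}

\begin{lemma}\label{lem:count}
Let $\phi\colon V\to\RR$.
\begin{enumerate}[(i)]
\item If $v\in C$ and $N_\phi(v)=0$, then $\phi$ is solvable at $v$.
\item If $v\notin C$ and $N_\phi(v)<D_\phi(v)$, then $\phi$ is solvable at $v$.
\item If $v\notin C$ has valence at most three in $G$ and $\phi$ is solvable at $v$, then $N_\phi(v)<D_\phi(v)$.
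\end{enumerate}
\end{lemma}

\begin{proof}
Write $N$ and $D$ for the two counts. In (i), any function satisfying (d) is a solution, and one exists by balancing. In (ii), fix any distinct points $p_e$. The functions satisfying (c) form a vector space of dimension $D+1$, on which (a) and (b) impose $N$ linear conditions. The solution space has dimension at least two, so it contains a non-constant function.

In (iii), let $R$ be a solution of degree $k$, so $1\le k\le D$. There is a descending direction, and hence there are at most two ascending ones. If there is at most one block, then $N\le k-1$, because a block lies in a fibre. Otherwise there are two singleton blocks and one pole. Then $R$ is a polynomial in a suitable coordinate, and $N\le\deg R'=k-1$.
\end{proof}

To build covers we need to turn the inequalities of Definition~\ref{def:solvable} into equalities. The next lemma applies to any finite set of directions with prescribed nonzero integers $s(e)$ and prescribed blocks. In the critical case we assume that no direction is descending.

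\begin{lemma}\label{lem:exact}
A solvable local problem has a solution for which the orders in (a) and (c) are exactly $|s(e)|$, distinct blocks have distinct values, and all other points in the fibres over these values are unramified.
\end{lemma}

\begin{proof}
Start with a solution $R$. For the directions $e$, choose small disjoint closed coordinate discs centred at the points $p_e$, such that $R$ has no zero, pole, or ramification point on the punctured discs. On each disc let $\chi$ be a smooth cutoff function, equal to $1$ near the centre and to $0$ near the boundary. Replace $R$ there by
\[
R+\eps\,\chi(z)\,z^{s(e)},
\]
where $\eps\in\CC$ is small and general. On a compact annulus containing the support of $d\chi$, the new map is still an orientation-preserving local diffeomorphism. Elsewhere it is meromorphic and non-constant. It is therefore a branched covering of the sphere. After pulling back the complex structure and uniformizing, it becomes a rational function with the same local degrees.

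The order at each $p_e$ is now exactly $|s(e)|$, and the values at the ascending points are unchanged. No other poles are created, and in the critical case no zeros are created.

Now choose new discs about the ascending points and repeat the construction, adding $\eps_U\chi$, where the small constant $\eps_U$ depends only on the block $U$. This moves the values of the blocks independently. It creates no ramification points and does not change the values at the other ramification points. General constants give the result.
\end{proof}

\subsection{Potentials}

\begin{definition}\label{def:potential}
A function $\phi\colon V\to\RR$ is a \emph{supersolution} if it vanishes on $C$ and is solvable at every non-critical vertex. It is a \emph{potential} if it is also solvable at every critical vertex.
\end{definition}

A supersolution has a descending direction at each non-critical vertex, since $R$ must have a pole. So it attains its minimum only on $C$, and is positive on $V\smallsetminus C$.

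\begin{theorem}\label{thm:potential}
The function $F$ is realizable if and only if every contracted component carries a potential.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:ABBR}, it suffices to pass between potentials and $H$-modifications.

\smallskip\noindent
{\sc I. From a modification to potentials.}
Let $\hat F\colon\hat\Gamma\to T$ be an $H$-modification, and let $\hat\phi(y)$ be the distance from $\hat F(y)$ to the line $\RR\subset T$. The zero set of $\hat\phi$ is the union of the closed non-contracted edges and rays of $\Gamma$. Indeed, these must map into $\RR$. Conversely, if $\hat F(y)\in\RR$, then some tangent direction at $y$ maps along $\RR$, and this is a non-contracted direction of $\Gamma$.

At every point where $\hat\phi>0$, some tangent direction maps towards $\RR$. So any tangent direction in which $\hat\phi$ decreases extends to a strictly decreasing path ending at a zero of $\hat\phi$. Such a path cannot leave $\Gamma$ or enter a contracted ray, since it could not return. Hence, at a point of a contracted component $G$, every tangent direction in which $\hat\phi$ decreases lies in $G$.

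Let $y$ be interior to an edge of $G$. The two outgoing slopes of $\hat\phi$ along the edge are nonzero integers, and at least one is negative, say $-a$. If the other is positive, it is at most $d_y=a$. So $\hat\phi$ is concave on each edge of $G$. Put $\phi=\hat\phi|_V$. By concavity, the outgoing slope of $\hat\phi$ in a direction $e$ is at least $s_\phi(e)$.

We claim that $R_v$ solves the problem at $v$. If $v\notin C$, choose the target coordinate so that the direction towards $\RR$ is $\infty$. If $v\in C$, choose it so that the positive and negative directions of $\RR$ are $0$ and $\infty$. Conditions (a), (c), and (d) follow from the preceding paragraphs. By concavity, two directions in one block point into the same component of $\{\hat\phi>\phi(v)\}$. The image of this component is connected and avoids $\hat F(v)$. As $T$ is a tree, the two directions have the same image, which gives (b).

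\smallskip\noindent
{\sc II. From potentials to a modification.}
Choose a potential $\phi$ on each contracted component. Near $\phi$, the local problems depend only on the signs of finitely many affine functions with rational coefficients. We may therefore take $\phi$ to have rational values.

Extend $\phi$ to $\Gamma$ as follows. It is zero on non-contracted edges and rays, and has slope $1$ on contracted rays. Orient a contracted edge so that $\delta=\delta_\phi(e)\ge0$. If $\delta<1$, use slope $1$ followed by slope $-1$. If $\delta\ge1$, use slope $\lceil\delta\rceil$ followed by slope $\lfloor\delta\rfloor$. On each contracted edge the extension is concave with nonzero slopes, and its outgoing slopes at the two ends are the numbers $s_\phi(e)$. By concavity, two ascending directions at $v$ lie in the same block exactly when they point into the same component of $\{\phi>\phi(v)\}$.

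\emph{The target.} Identify two points of height $\phi=t>0$ if they lie in the same component of $\{\phi\ge t\}$. Identify two points of height $0$ if they have the same image under $F$. The points of height $0$ give a copy of $\RR$. For $0<t'<t$, each component of $\{\phi\ge t\}$ lies in a unique component of $\{\phi\ge t'\}$. The quotient is therefore a metric tree containing $\RR$, on which $\phi$ descends to the distance from $\RR$. Attach a ray at each finite leaf, and call the result $T$.

Let $\pi\colon\Gamma\to T$ be the induced map. Its slopes are those of $\phi$ on the contracted part and those of $F$ elsewhere, up to sign. Two tangent directions at $y$ in which $\phi$ increases have the same image exactly when they point into the same component of $\{\phi>\phi(y)\}$.

\emph{The local maps.} The outgoing slopes at any $y\in\Gamma$ define a local problem, which is solvable. At a vertex this is the hypothesis, since contracted rays only add singleton blocks of slope $1$. At an interior point of a contracted edge or ray, the slopes are $-a<0$ and $b\le a$, and $z^a$ is a solution. At an interior point of a non-contracted edge or ray, a monomial is again a solution. Let $R_y$ be a solution as in Lemma~\ref{lem:exact}, and let $d_y$ be its degree.

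\emph{The source.} Let $\xi$ be a direction at $\pi(y)$ pointing away from $\RR$, and let $m$ be the sum of the slopes of the directions of $\Gamma$ at $y$ over $\xi$. Then $m\le d_y$, because a block lies in a fibre of $R_y$. Attach at $y$ exactly $d_y-m$ copies of the branch of $T$ in the direction $\xi$, and map each isometrically to that branch. The number $d_y-m$ vanishes unless $y$ is a vertex, a point where $\phi$ bends, or a preimage of a vertex of $T$. So only finitely many trees are attached.

The resulting map is compatible with the retractions and satisfies (i) and (ii) in the definition of an $H$-modification. At $y\in\Gamma$, the function $R_y$ verifies (iii). The new directions are assigned the remaining, unramified, points of the fibres over the block values, and we use a general fibre when $m=0$. On the attached trees we use the identity map.
\end{proof}

\begin{corollary}\label{cor:cyclewise}
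Suppose that, on each cycle of $G$, the distance to $C$ attains its minimum at two or more vertices. Then $G$ carries a potential.
\end{corollary}

\begin{proof}
Let $\phi$ be the distance to $C$. All $s_\phi(e)$ are $\pm1$, and each non-critical vertex has a descending direction. If $\beta_\phi(v)>0$, then $v$ is the unique lowest vertex of some cycle, contrary to the hypothesis. So $N_\phi=0$ everywhere, and Lemma~\ref{lem:count} applies.
\end{proof}

\section{Barriers}

\subsection{The alternative}
We now describe the obstruction to the existence of a potential.

\begin{definition}\label{def:barrier}
A \emph{barrier} is a pair $(\psi,c)$, where $\psi\colon V\to\RR$ and $c\in C$ maximizes $\psi|_C$, such that $\psi$ is unsolvable at $c$ and at every non-critical vertex. A function $\psi$ is \emph{regular} if no $\delta_\psi(e)$ is a nonzero integer.
\end{definition}

\begin{lemma}\label{lem:notboth}
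A contracted component cannot carry both a potential and a barrier.
\end{lemma}

\begin{proof}
Let $\phi$ be a potential and $(\psi,c)$ a barrier. Since $\phi$ vanishes on $C$, the maximum of $\psi-\phi$ is attained at $c$ or at a non-critical vertex. By Lemma~\ref{lem:mono}, $\psi$ is solvable there, a contradiction.
\end{proof}

\begin{proposition}\label{prop:barrier}
If $G$ carries no potential, then it carries a barrier $(\psi,c)$ such that $\psi$ is injective, regular, and has no descending direction at any critical vertex.
\end{proposition}

\begin{proof}
We first show that supersolutions exist. Since $G$ is connected and $C$ is nonempty, the discrete Dirichlet problem gives a function $u$ vanishing on $C$ with $\sum_e\delta_u(e)=-1$ at each non-critical vertex $v$. For $\phi=Mu$ we have
\[
N_\phi(v)-D_\phi(v)\le h+\sum_e(\delta_\phi(e)+1)=h+\operatorname{val}_G(v)-M.
\]
For large $M$, this is a supersolution by Lemma~\ref{lem:count}.

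The supersolutions form a closed subset of $\RR_{\ge0}^V$. Choose one, $\phi$, for which $\sum_v\phi(v)$ is minimal. It is not a potential, so it is unsolvable at some $c\in C$.

Let $A$ be a nonempty set of non-critical vertices, with indicator function $\mathbf 1_A$. For small $\eps>0$, the local problems of $\phi-\eps\mathbf 1_A$ do not depend on $\eps$. By minimality, this function is not a supersolution. By Lemma~\ref{lem:mono}, it is solvable at the non-critical vertices outside $A$. So it is unsolvable at some vertex of $A$. Start from $A=V\smallsetminus C$ and remove such vertices one at a time. This gives an ordering $v_0,\dots,v_m$ of $V$ in which $v_0=c$, the other critical vertices come next, and, for each non-critical $v_i$,
\[
\phi-\eps\mathbf 1_{A_i}\ \text{ is unsolvable at }v_i,\qquad\text{where }A_i=\{v_i,\dots,v_m\}.
\]

Define $\psi(v_j)=\phi(v_j)-j\eps$. We compare $\psi$ with $\phi-\eps\mathbf 1_{A_i}$ at $v_i$. For $j<i$, both perturbations slightly increase the difference $\phi(v_j)-\phi(v_i)$. For $j>i$, the first slightly decreases it and the second leaves it unchanged. A sufficiently small decrease affects neither the integers $s(e)$ nor membership in $S(v_i)$. The two functions therefore pose the same problem at $v_i$, and $\psi$ is unsolvable there.

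For the same reason, $\psi$ and $\phi$ pose the same problem at $v_0=c$. Hence $(\psi,c)$ is a barrier. For small $\eps$ it is injective and regular. At a critical vertex we have $\delta_\phi\ge0$, so $\delta_\psi>-1$.
\end{proof}

Theorem~\ref{thm:D} follows from Theorem~\ref{thm:potential}, Lemma~\ref{lem:notboth}, and Proposition~\ref{prop:barrier}.

\section{Results in arbitrary genus}

In this section we relate barriers to critical flows and prove Theorem~\ref{thm:A}. We write $\psi\cdot B=\sum_v\psi(v)B(v)$.

\subsection{The polytope of break divisors}
The break divisors are the lattice points of
\[
P=\{B\in\RR^V: B(V)=h\ \text{ and }\ B(S)\ge g(S)\text{ for all }S\subset V\}.
\]
Its points are nonnegative. They vanish at every vertex $v$ that lies on no cycle, as one sees by taking $S=V\smallsetminus\{v\}$. Let $P_\psi$ be the face on which $B\mapsto\psi\cdot B$ is minimal. The following is an instance of Edmonds' greedy algorithm.

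\begin{lemma}\label{lem:greedy}
Let $\psi\colon V\to\RR$ and $v\in V$.
\begin{enumerate}[(i)]
\item If $\psi$ is injective, then $P_\psi=\{\beta_\psi\}$.
\item In general, the minimum of $B(v)$ over $B\in P_\psi$ is $\beta_\psi(v)$.
\item If $v$ has valence at most three in $G$ and has a descending direction, then $B(v)\le1$ on $P_\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\psi$ is injective. For $S\subset V$, supermodularity gives
\[
\beta_\psi(S)\ge\sum_{w\in S}\Bigl(g\bigl((S_\psi(w)\cap S)\cup\{w\}\bigr)-g\bigl(S_\psi(w)\cap S\bigr)\Bigr)=g(S),
\]
with equality when $S$ is a superlevel set of $\psi$. In particular $\beta_\psi\in P$.

For arbitrary $\psi$ and $B\in P$, we have
\[
\psi\cdot B=h\min\psi+\int_{\min\psi}^\infty B(\{\psi>t\})\,dt.
\]
Let $\psi'$ be any injective function obtained from $\psi$ by breaking ties. Then $\beta_{\psi'}(S)=g(S)$ on every superlevel set $S$ of $\psi$. So $P_\psi$ consists exactly of the points of $P$ with this property, and (i) follows.

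For $B\in P_\psi$ and $S=S_\psi(v)$, we get $B(v)=B(S\cup\{v\})-g(S)\ge\beta_\psi(v)$. Equality holds for $\beta_{\psi'}$ if ties are broken in favour of $v$. This proves (ii).

Finally, let $S=\{\psi\ge\psi(v)\}$. On $P_\psi$ we have $B(v)\le g(S)-g(S\smallsetminus\{v\})$. In (iii), the vertex $v$ has valence at most two in $G[S]$, so this bound is at most $1$.
\end{proof}

\subsection{Sufficiency of well-spacedness}
A regular function $\psi$ determines a flow $\tau_\psi$, which sends $\lfloor|\delta_\psi(e)|\rfloor$ units along each edge from its higher to its lower endpoint. At a vertex $v$, an ascending direction carries $s_\psi(e)-1$ units in, and a descending direction carries $|s_\psi(e)|$ units out. Hence
\begin{equation}\label{eq:excess}
N_\psi-D_\psi=\beta_\psi+\partial\tau_\psi.
\end{equation}

Let $\omega\colon\RR\to\RR$ be the piecewise linear interpolation of $k\mapsto\binom{|k|+1}{2}$ on the integers. It is convex. Its subdifferential at an integer $k$ is $[k,k+1]$, $[-1,1]$, or $[k-1,k]$, according as $k$ is positive, zero, or negative. Orient the edges of $G$. For a flow $\tau$, the function $\psi$ is regular with $\tau_\psi=\tau$ if and only if
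\begin{equation}\label{eq:slack}
\frac{\psi(\operatorname{tail}e)-\psi(\operatorname{head}e)}{\ell(e)}\ \text{ is interior to the subdifferential of $\omega$ at $\tau(e)$, for every }e.
\end{equation}

\begin{proposition}\label{prop:unique}
Suppose $G$ carries no potential. Then there are a regular barrier $(\psi,c)$ and an effective divisor $X$ of degree $h-1$ such that $(\tau_\psi,c)$ is the only critical flow of minimal cost for $X$. Its break divisor is $\beta_\psi$, which is a vertex of $P$.
\end{proposition}

\begin{proof}
Take the barrier of Proposition~\ref{prop:barrier}. By Lemma~\ref{lem:count}(ii), the divisor $N_\psi-D_\psi$ is nonnegative at each non-critical vertex. At critical vertices $D_\psi=0$, and $N_\psi(c)\ge1$ by Lemma~\ref{lem:count}(i). By \eqref{eq:excess}, the divisor
\[
X=\beta_\psi+\partial\tau_\psi-c
\]
is effective. It has degree $h-1$, and $(\tau_\psi,c)$ is a critical flow for it by Lemma~\ref{lem:greedy}(i).

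Let $(\tau,c')$ be any critical flow for $X$, with break divisor $B=X+c'-\partial\tau$. Then
\[
\cost(\tau)+\psi\cdot X=\bigl(\cost(\tau)+\psi\cdot\partial\tau\bigr)+\psi\cdot B-\psi(c').
\]
By \eqref{eq:slack}, the first term on the right is minimized only by $\tau=\tau_\psi$. By Lemma~\ref{lem:greedy}(i), the second is minimized only by $B=\beta_\psi$. The third is minimized only by $c'=c$, since $\psi$ is injective.
\end{proof}

So a well-spaced component carries a potential. With Theorem~\ref{thm:potential}, this proves the first assertion of Theorem~\ref{thm:A}.

\subsection{Necessity of well-spacedness}
We use the integrality theorem of Edmonds and Giles \cite{EG}. It states that, for a finite directed graph, an integer-valued submodular function $b$ on its sets of vertices, and integer bounds $l\le u$ on its arcs, the polytope
\[
\{y: l\le y\le u\ \text{ and }\ \partial y(S)\le b(S)\text{ for all }S\}
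\]
has integer vertices.

\begin{lemma}\label{lem:dual}
Suppose $(\tau,c)$ is the only critical flow of minimal cost for $X$, and let $B$ be its break divisor. Then there is a regular function $\psi$ such that $\tau_\psi=\tau$, the vertex $c$ maximizes $\psi|_C$, and $B$ lies in the relative interior of $P_\psi$.
\end{lemma}

\begin{proof}
Let $E$ be the edge set of $G$. Extend the cost to real $1$-chains by $\cost(\sigma)=\sum_e\ell(e)\,\omega(\sigma(e))$. Let $\Delta\subset\RR^C$ be the standard simplex, and put
\[
Q=\{(\sigma,\mu)\in\RR^E\times\Delta: X+\mu-\partial\sigma\in P\}.
\]
The lattice points of $Q$ are the critical flows for $X$.

Add a vertex $*$ and, for each $c'\in C$, an arc from $c'$ to $*$ carrying $\mu(c')\in[0,1]$. Then $Q$ is cut out by the inequalities $\partial y(S)\le b(S)$ for $y=(\sigma,\mu)$, where
\[
b(S)=X(S\cap V)-g(S\cap V)+|S\cap\{*\}|.
\]
Indeed, the sets $V$ and $\{*\}$ force $\sum\mu(c')=1$, the subsets of $V$ give the inequalities of $P$, and the remaining inequalities follow from these. The function $b$ is submodular. By the Edmonds--Giles theorem, the intersection of $Q$ with each unit lattice cube has integer vertices. The cost is affine on each such cube. Hence $(\tau,c)$ is the only minimizer of the cost on all of $Q$.

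Extend the cost by $+\infty$ outside $Q$. This is a polyhedral convex function with a unique minimizer, so $0$ is interior to its subdifferential at $(\tau,c)$. Write $\mathcal N$ for outer normal cones, $\partial^*$ for the transpose of $\partial$, and $J\subset\RR^E$ for the box that is the subdifferential of $\cost$ at $\tau$. By the sum and chain rules for polyhedral functions \cite[Theorems~23.8 and~23.9]{Roc}, the subdifferential at $(\tau,c)$ is
\[
\bigl(J\times\mathcal N_\Delta(c)\bigr)+\bigl\{(\partial^*\psi,-\psi|_C):-\psi\in\mathcal N_P(B)\bigr\}.
\]
Relative interiors commute with sums and linear images \cite[Section~6]{Roc}. So there is a function $\psi$ such that $-\partial^*\psi$ is interior to $J$, the restriction $\psi|_C$ lies in $\mathcal N_\Delta(c)$, and $-\psi$ is in the relative interior of $\mathcal N_P(B)$. The first statement is \eqref{eq:slack}. The second says that $c$ maximizes $\psi|_C$. The third says that $P_\psi$ is the smallest face containing $B$.
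\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
It remains to treat the case where all valences are at most three and some contracted component $G$ is not well-spaced. Choose $X$ with a unique minimal critical flow $(\tau,c)$, and take $B$ and $\psi$ as in Lemma~\ref{lem:dual}. We show that $(\psi,c)$ is a barrier.

Let $v$ be non-critical. If it has no descending direction, then $\psi$ is unsolvable at $v$. Otherwise, by Lemma~\ref{lem:greedy}(iii), the $v$-coordinate takes values in $[0,1]$ on $P_\psi$. It takes an integer value at the relative interior point $B$, so it is constant on $P_\psi$. By Lemma~\ref{lem:greedy}(ii), $B(v)=\beta_\psi(v)$. Now \eqref{eq:excess} gives
\[
N_\psi(v)-D_\psi(v)=B(v)+\partial\tau(v)=X(v)\ge0,
\]
and $\psi$ is unsolvable at $v$ by Lemma~\ref{lem:count}(iii).

Since $h\ge1$, the vertex $c$ meets an edge of $G$. By balancing and the bound on valence, it is a leaf of $G$, and its other two flags have slopes $\pm d$. Thus $B(c)=0$ and $\partial\tau(c)=X(c)+1\ge1$. The direction $e$ at $c$ therefore has $s_\psi(e)\ge2$. But $z^d$ is unramified on $\CC^*$, so $\psi$ is unsolvable at $c$. By Theorem~\ref{thm:D}, $F$ is not realizable.
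\end{proof}

\section{Genus two results}

In this section $G$ is a contracted component of genus two, with arbitrary valences. Its \emph{core} is its smallest connected subgraph of genus two. This is either a $\Theta$ graph or a \emph{dumbbell}: two cycles $Z_1,Z_2$ joined by a \emph{bar} of length $L\ge0$ from $w_1\in Z_1$ to $w_2\in Z_2$. The case $L=0$ is the figure eight.

\subsection{Minimal flows}
For a $\Theta$ core we use the notation of the introduction. For a dumbbell, we define $\gamma_x$, $\bar x$, $\lambda(x)$, and $\langle x,y\rangle$ in the same way, with
\[
\kappa(p,q)=\min\bigl\{\operatorname{dist}(p,Z_1)+\operatorname{dist}(q,Z_2),\ \operatorname{dist}(p,Z_2)+\operatorname{dist}(q,Z_1)\bigr\}.
\]
Two points of a dumbbell are \emph{conjugate} if they lie in the same $Z_i\smallsetminus\{w_i\}$ and one is the image of the other under the reflection of $Z_i$ fixing $w_i$.

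\begin{lemma}\label{lem:flows2}
Let $x,c\in V$. The minimal cost of a flow $\tau$ for which $B=x+c-\partial\tau$ is a break divisor is $\lambda(x)+\lambda(c)+\langle x,c\rangle$.
\begin{enumerate}[(i)]
\item If $\bar x$ and $\bar c$ are not conjugate, then the minimal flow is unique and $B$ is a vertex of $P$. The flow is the sum of two possibly constant paths, from the points of $B$ to $x$ and to $c$, which meet exactly in $\gamma_x\cap\gamma_c$.
\item If $\bar x$ and $\bar c$ are conjugate, then either there are two minimal flows, or $B$ is not a vertex of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a $\Theta$ graph, the break divisors are the sums of two vertices that are not both interior to the same arc. On a dumbbell, they are the sums of a vertex of $Z_1$ and a vertex of $Z_2$.

Suppose a break divisor $b_1+b_2$ is not a vertex of $P$. Since $P\subset\RR^V_{\ge0}$, we must have $b_1\ne b_2$ and $(1\pm\eps)b_1+(1\mp\eps)b_2\in P$ for small $\eps$. Then every cycle contains both points, so they are the branch vertices of a $\Theta$ graph. Conversely, that divisor is the midpoint of $2b_1,2b_2\in P$.

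Break divisors are supported on the core. So outside the core the flow must be $\gamma_x+\gamma_c$, at cost $\lambda(x)+\lambda(c)+\operatorname{length}(\gamma_x\cap\gamma_c)$. It remains to move a break divisor to $p+q$ within the core, where $\{p,q\}=\{\bar x,\bar c\}$. Any such flow decomposes without cancellation into two paths and some cycles, and its cost is at least their total length.

\emph{The $\Theta$ graph.} If $p$ and $q$ are not interior to the same arc, the zero flow is the unique minimizer. In this case they are conjugate exactly when they are the two branch vertices. Otherwise, identify the arc with $[0,M]$, with $0<p\le q<M$. One of the paths starts outside the open arc. So the minimum is $\min\{p,M-q\}=\kappa(p,q)$, attained only by the shorter of the segments $[0,p]$ and $[q,M]$. There is a tie exactly when $p$ and $q$ are conjugate.

\emph{The dumbbell.} Let $t$ be the distance from $w_1$, taken with a negative sign on $Z_1$. The distances to $Z_1$ and $Z_2$ are $\max\{t,0\}$ and $\max\{L-t,0\}$. Their difference is strictly increasing in $t$.

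If $t(p)<t(q)$, the total length is therefore minimized only by joining $Z_1$ to $p$ and $Z_2$ to $q$ along shortest paths. These paths are unique, since $t(p)$ is not the maximum of $t$ and $t(q)$ is not its minimum. They lie in $\{t\le t(p)\}$ and $\{t\ge t(q)\}$, so they are disjoint. If $p=q$, the shortest paths from the two cycles meet only at $p$. They are unique unless $p$ is antipodal to some $w_i$ on $Z_i$, that is, self-conjugate, and then there are two choices. If $t(p)=t(q)$ and $p\ne q$, the points are conjugate and the reflection exchanges two minimizers. In every case the two paths share no edge, so the cost is $\kappa(p,q)$.
\end{proof}

\subsection{The full realizability criterion}
For a critical vertex $c$, let $n$ be the number of its non-contracted flags and let $d$ be the sum of its positive outgoing slopes. Call $c$ \emph{exceptional} if its nonzero slopes are $(m,m,-m,-m)$ for some $m$.

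\begin{theorem}\label{thm:genus2}
A contracted component of genus two carries a potential if and only if the following holds for every vertex $x$. Either the minimum of $\lambda(c)+\langle x,c\rangle$ over $c\in C$ is attained at least twice, or its unique minimizer $c$ satisfies one of these conditions.
\begin{enumerate}[(i)]
\item The locations $\bar x$ and $\bar c$ are conjugate.
\item The core is a dumbbell, $\bar x=\bar c$ is a point $v\notin\{x,c\}$ of the closed bar, and either $v$ is an end of the bar or $\gamma_x\cap\gamma_c=\{v\}$.
\item The locations are not conjugate, and $c$ meets the requirement in the appropriate row below, where $\tau$ is the flow of Lemma~\ref{lem:flows2}(i).
\end{enumerate}
\begin{center}\upshape
\begin{tabular}{lll}
\toprule
Position of $c$ & Type & Requirement\\
\midrule
not on $\gamma_x$, and $\tau$ does not enter $c$ & $(1,1)$ & $d\ge2$\\
not on $\gamma_x$, and $\tau$ enters $c$ & $(2)$ & $n\ge3$\\
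\midrule
on $\gamma_x$, off the core & $(3)$ & $n\ge4$, not exceptional\\
on $\gamma_x$, interior to an arc or in $Z_i\smallsetminus\{w_i\}$ & $(2,1)$ & $n\ge3$ and $d\ge3$\\
on $\gamma_x$, a branch vertex of $\Theta$ & $(1,1,1)$ & $d\ge3$\\
on $\gamma_x$, interior to the bar & $(2)(2)$ & $n\ge4$\\
on $\gamma_x$, an end of the bar, $L>0$ & $(2)(1,1)$ & $n\ge3$\\
on $\gamma_x$, the centre of a figure eight & $(1,1)(1,1)$ & $d\ge2$\\
\bottomrule
\end{tabular}
\end{center}
\end{theorem}

The middle column is used only in the proof. The \emph{type} of a local problem lists the integers $s(e)$ block by block. We omit singleton blocks with $s(e)=1$, which impose no condition.

\begin{lemma}\label{lem:table}
At a critical vertex, a local problem of a type in the table is solvable if and only if the corresponding requirement holds.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n$ be the nonzero slopes. A function $R$ satisfying (d) has degree $d$. The form $dR/R$ has $n$ simple poles, so $R$ has $n-2$ ramification points over $\CC^*$, counted with multiplicity. Hence the integers in each block sum to at most $d$, and $\sum(s(e)-1)\le n-2$, summing over ascending directions. This gives the necessity of all the inequalities.

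We can choose $R$ so that these $n-2$ ramification points are simple. To do so, add $\eps\chi(z)z$ near each of them, as in the proof of Lemma~\ref{lem:exact}. Such an $R$ solves every type other than $(3)$ when the requirement holds. Here we use that $n\ge3$ implies $d\ge2$, and that the fibre through a simple ramification point contains another point when $d\ge3$.

For type $(3)$, place the marked point at $\infty$ and write $R=\prod(z-z_i)^{a_i}$. Expanding $\log R$ at $\infty$, we see that we need distinct $z_i\in\CC$ with
\[
\sum a_iz_i=\sum a_iz_i^2=0.
\]
The quadratic form $\sum a_iz_i^2$ is nondegenerate, and $\mathbf 1=(1,\dots,1)$ is isotropic. It induces a nondegenerate form on $W=\mathbf 1^\perp/\CC\mathbf 1$, which has dimension $n-2$. For $n\ge3$, each $z_i-z_j$ is a nonzero linear form on $W$. If $n\ge5$, the isotropic cone is irreducible and spans $W$, so its general point is a solution.

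If $n=4$, there are two isotropic lines. Suppose a non-constant solution of the two equations has a repeated entry. It takes at most three values, so by the Vandermonde determinant the $a_i$ at each value sum to zero. It thus comes from a splitting of the $a_i$ into two pairs with sum zero. Conversely, each such splitting gives an isotropic line. Both lines arise in this way exactly when there are two splittings, that is, when the vertex is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus2}]
Fix $x$. By Lemma~\ref{lem:flows2}, the following two statements are equivalent:
\begin{itemize}
\item there is a unique minimal critical flow $(\tau,c)$ for $X=x$, and its break divisor $B$ is a vertex of $P$;
\item the function $\lambda(c)+\langle x,c\rangle$ has a unique minimizer $c$, and (i) fails.
\end{itemize}
Assume they hold, and let $\psi$ be any regular function with $\tau_\psi=\tau$ and $\beta_\psi=B$. We determine where $\psi$ is solvable.

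The number $N_\psi(v)$ is $B(v)$ plus the inflow at $v$. So it counts how many of the two paths of Lemma~\ref{lem:flows2}(i) contain $v$. The number $D_\psi(v)$ counts those that contain $v$ and do not end there. If $N_\psi(v)=1$, the type at $v$ is $(2)$ when $\tau$ enters $v$, and $(1,1)$ otherwise.

We have $N_\psi(v)=2$ exactly when $v\in\gamma_x\cap\gamma_c$. The type is then given by the position of $v$, as in the last six rows of the table. To see this, recall that $B(v)=\sum_U(|U|-1)$, and that two directions can share a block only if they lie on a common cycle. The six cases are as follows.
\begin{itemize}
\item Off the core, $B(v)=0$ and two units enter along one edge.
\item Inside an arc or in $Z_i\smallsetminus\{w_i\}$, we have $B(v)=1$. The two core directions form a block, and one unit enters along one of them.
\item At a branch vertex of $\Theta$, we have $B(v)=2$, and the three core directions form a block.
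\item Inside the bar, $B(v)=0$ and one unit enters from each side.
\item At an end of a bar of positive length, $B(v)=1$. The two directions of the cycle form a block, and one unit enters along the bar.
\item At the centre of a figure eight, $B(v)=2$ and each cycle gives a block.
\end{itemize}
By Lemma~\ref{lem:table}, $\psi$ is solvable at $c$ if and only if (iii) holds.

Now let $v$ be non-critical. A solution has degree at most $D_\psi(v)\le N_\psi(v)\le2$. A function of degree one satisfies none of the conditions counted by $N_\psi(v)$. So solvability requires $D_\psi(v)=2$, which means that $v\in\gamma_x\cap\gamma_c$ and $v\ne x$. The types $(3)$, $(2,1)$, and $(1,1,1)$ are impossible in degree two. The types $(2)(1,1)$ and $(1,1)(1,1)$ are solved by $z^2$ or $z+z^{-1}$, according as there are one or two descending directions. The type $(2)(2)$ is solved by $z+z^{-1}$ but by no quadratic polynomial. So it is solvable exactly when the two paths leave $v$ along different edges.

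A vertex $v$ as in (ii) is automatically non-critical, since otherwise it would give a smaller value than $c$. We conclude that $\psi$ is solvable at some non-critical vertex if and only if (ii) holds.

Suppose $G$ has no potential. Proposition~\ref{prop:unique} gives a vertex $x$ and a barrier to which this analysis applies. So for this $x$ the minimizer is unique and (i)--(iii) all fail.

Conversely, suppose that for some $x$ the minimizer is unique and (i)--(iii) all fail. Take $\psi$ from Lemma~\ref{lem:dual}. Since $B$ is a vertex, $P_\psi=\{B\}$, and so $\beta_\psi=B$ by Lemma~\ref{lem:greedy}(ii). The analysis shows that $(\psi,c)$ is a barrier, and there is no potential.
\end{proof}

\begin{remark}\label{rem:genus1}
The same proof applies to a component of genus one. Every break divisor is then a vertex of $P$, and a minimal flow is a single path. No non-critical vertex is solvable, and only the first two rows of the table occur. So a potential exists if and only if the distance from the cycle to $C$ is attained twice, or the unique nearest critical vertex is off the cycle with $n\ge3$, or it is on the cycle with $d\ge2$. Compare \cite{Ni,RSW,LNR}. Components of genus zero always carry potentials, by Corollary~\ref{cor:cyclewise}. This covers all balanced functions whose contracted components have genus at most two.
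\end{remark}

\subsection{Consequences for the $\Theta$ graph}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
All contracted components other than $G$ are trees. Condition (ii) of Theorem~\ref{thm:genus2} does not arise. A critical vertex off the core falls in the second or third row of the table, so (iii) fails when $n=2$. The result follows from Theorems~\ref{thm:potential} and~\ref{thm:genus2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Each cycle of $\Theta$ contains two of the arcs, so (i) follows from Corollary~\ref{cor:cyclewise}.

For (ii), fix $x$ and call $\lambda(c)+\langle x,c\rangle$ the \emph{value} of $c$. Since the locations of $c_1$ and $c_2$ are conjugate,
\[
\kappa(\bar x,\bar c_1)=\kappa(\bar x,\bar c_2)\le\kappa(\bar c_1,\bar c_2).
\]
Moreover, one of the paths $\gamma_x\cap\gamma_{c_i}$ is contained in $\gamma_{c_1}\cap\gamma_{c_2}$. So one of $c_1,c_2$ has value at most $\lambda_0+\langle c_1,c_2\rangle$, while all other critical vertices have at least this value.

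Suppose the minimizer is unique. It must be one of these two, say $c_2$. Then $c_1$ has strictly larger value, so $\gamma_x\cap\gamma_{c_1}$ has positive length. Hence $\bar x=\bar c_1$, which is conjugate to $\bar c_2$. By Theorem~\ref{thm:genus2}, $F$ is realizable.

For sharpness, take exactly three critical vertices, all simple, with $\lambda_0>0$. Let $\bar c_1\ne\bar c_2$ be conjugate interior points of one arc, and let $\bar c_3$ be interior to another arc. For $x=\bar c_1$, both $c_1$ and $c_2$ have value $\lambda_0+\langle c_1,c_2\rangle$, and $c_3$ has value $\lambda(c_3)$. If $\lambda(c_3)<\lambda_0+\langle c_1,c_2\rangle$, then $F$ is not realizable, by Theorem~\ref{thm:B}.
\end{proof}

\section{Higher valence and the Hurwitz existence problem}

\subsection{The reduction}
The exceptional slopes in Theorem~\ref{thm:genus2} reflect branch data that satisfy the Riemann--Hurwitz formula but belong to no cover. For $m=2$, they are the classical data $(2,2),(2,2),(3,1)$ in degree four. As the genus grows, all branch data of rational functions appear.

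\begin{proposition}\label{prop:hurwitz}
Let $\mu_1,\dots,\mu_r$ be partitions of $d$, with $r\ge3$. There is an explicit balanced function that is realizable if and only if some map $\PP^1\to\PP^1$ of degree $d$ has ramification profiles $\mu_1,\dots,\mu_r$ over $r$ distinct points.
\end{proposition}

\begin{proof}
Start with a vertex $c$ carrying rays whose slopes are the parts of $\mu_1$ and the negatives of the parts of $\mu_2$. For each $k\ge3$, add a vertex $z_k$. For each part $b$ of $\mu_k$, add a vertex $y$, joined to $c$ by an edge of length $1/b$ and to $z_k$ by an edge of length $1$. Join $y$ by edges of length $1/2$ to $b-1$ new vertices $u$, each carrying a loop. Let $F$ contract all bounded edges.

Put $\phi(c)=0$, $\phi(y)=1$, and $\phi(z_k)=\phi(u)=2$. At $c$ there is one block for each $k\ge3$, and its integers $s(e)$ are the parts of $\mu_k$. Each block must fill a whole fibre. So $\phi$ is solvable at $c$ exactly when the required map exists. At the vertices $y$, $u$, and $z_k$, the pair $(N_\phi,D_\phi)$ is $(b-1,b)$, $(1,2)$, and $(0,j)$ respectively, where $j$ is the number of parts of $\mu_k$. Thus, if the map exists, $\phi$ is a potential by Lemma~\ref{lem:count}.

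If it does not exist, consider $\psi=(1-\eps)\phi$ for small $\eps>0$. The problem at $c$ is unchanged. At $z_k$ there is no descending direction. At $u$, a function of degree one would have to take a value twice. At $y$, a non-constant polynomial of degree at most $b-1$ would need $b-1$ finite ramification points. So $(\psi,c)$ is a barrier, and Theorem~\ref{thm:D} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBR1} O.~Amini, M.~Baker, E.~Brugall\'e, and J.~Rabinoff, \emph{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. 2 (2015), Art.~7.

\bibitem{ABBR2} O.~Amini, M.~Baker, E.~Brugall\'e, and J.~Rabinoff, \emph{Lifting harmonic morphisms II: tropical curves and metrized complexes}, Algebra Number Theory 9 (2015), 267--315.

\bibitem{ABKS} Y.~An, M.~Baker, G.~Kuperberg, and F.~Shokrieh, \emph{Canonical representatives for divisor classes on tropical curves and the matrix-tree theorem}, Forum Math. Sigma 2 (2014), e24.

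\bibitem{BN} M.~Baker and S.~Norine, \emph{Riemann--Roch and Abel--Jacobi theory on a finite graph}, Adv. Math. 215 (2007), 766--788.

\bibitem{Ben} F.~Benirschke, \emph{The closure of double ramification loci via strata of exact differentials}, arXiv:2012.07703.

\bibitem{CFPU} M.-W.~Cheung, L.~Fantini, J.~Park, and M.~Ulirsch, \emph{Faithful realizability of tropical curves}, Int. Math. Res. Not. (2016), 4706--4727.

\bibitem{CD} F.~Cools and J.~Draisma, \emph{On metric graphs with prescribed gonality}, J. Combin. Theory Ser. A 156 (2018), 1--21.

\bibitem{Dhar} D.~Dhar, \emph{Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett. 64 (1990), 1613--1616.

\bibitem{EG} J.~Edmonds and R.~Giles, \emph{A min-max relation for submodular functions on graphs}, Ann. Discrete Math. 1 (1977), 185--204.

\bibitem{JR} D.~Jensen and D.~Ranganathan, \emph{Brill--Noether theory for curves of a fixed gonality}, Forum Math. Pi 9 (2021), e1.

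\bibitem{Katz} E.~Katz, \emph{Lifting tropical curves in space and linear systems on graphs}, Adv. Math. 230 (2012), 853--875.

\bibitem{LNR} M.~Lam, C.~K.~Ng, and D.~Ranganathan, \emph{Combinatorics of Hurwitz degenerations and tropical realizability}, arXiv:2410.20831.

\bibitem{LM} Y.~Luo and M.~Manjunath, \emph{Smoothing of limit linear series of rank one on saturated metrized complexes of algebraic curves}, arXiv:1411.2325.

\bibitem{MZ} G.~Mikhalkin and I.~Zharkov, \emph{Tropical curves, their Jacobians and theta functions}, in Curves and abelian varieties, Contemp. Math. 465, Amer. Math. Soc., 2008, 203--230.

\bibitem{MUW} M.~M\"oller, M.~Ulirsch, and A.~Werner, \emph{Realizability of tropical canonical divisors}, J. Eur. Math. Soc. 23 (2021), 185--217.

\bibitem{Ni} T.~Nishinou, \emph{Correspondence theorems for tropical curves I}, arXiv:0912.5090.

\bibitem{RSW} D.~Ranganathan, K.~Santos-Parker, and J.~Wise, \emph{Moduli of stable maps in genus one and logarithmic geometry, II}, Algebra Number Theory 13 (2019), 1765--1805.

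\bibitem{Roc} R.~T.~Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{Sp} D.~Speyer, \emph{Parameterizing tropical curves I: curves of genus zero and one}, Algebra Number Theory 8 (2014), 963--998.

\end{thebibliography}

\end{document}
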